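\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\mean}{\mathsf{M}}
\newcommand{\ceff}{c_{\mathrm{eff}}}

\begin{document}

\title[Quantum Invariants and Hyperbolic Volume]
{Quantum Invariants and Hyperbolic Volume: Generic Surface Bundles and Double-Torus Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $SO(3)$ quantum representations of a closed surface from below by hyperbolic volume. For every genus $g\ge2$, every odd level $r\geq5$, and a set of mapping classes of density one, $4\pi/r$ times the logarithm of the spectral radius is at least $(1-3/r)(1-4/r)$ times the volume of the mapping torus. This is the lower bound of the Chen--Yang volume conjecture, with the predicted constant, when the manifold is taken generic before the level tends to infinity. For $g=2$ and $r=5$ we find the exact law $\log|Z_5(M)|\sim\frac{6}{25\pi}\Vol(M)$. We also show that the Jones polynomial of a generic double-torus knot at $e^{4\pi i/5}$ grows like the power $4/5$ of its length.
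\end{abstract}

\maketitle

\section{Introduction}

The mapping class group of a surface acts on the Kauffman bracket skein algebra, and quantum invariants can be computed from this action. In genus one it is the $SL(2;\mathbb{Z})$ action on the double affine Hecke algebra (DAHA), which Cherednik used for torus knots~\cite{Ch}. In order to reach hyperbolic knots, Hikami~\cite{Hi} glued the rank-one DAHAs of the once-punctured torus and the $4$-punctured sphere. He passed through the twice-punctured torus to the genus-two surface, and applied Dehn twists to a simple closed curve to obtain polynomials for double-torus knots. See also~\cite{CS}.

At a root of unity these automorphisms become conjugations by the quantum representation $\rho_r$, and the trace of $\rho_r(\phi)$ is the Witten--Reshetikhin--Turaev invariant $Z_r(M_\phi)$ of the mapping torus. The main new feature expected beyond genus one is hyperbolic volume. Following Kashaev~\cite{Ka} and Murakami--Murakami~\cite{MuMu}, Chen and Yang~\cite{CY} conjectured that
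\begin{equation}\label{CY}
\lim_{r\to\infty,\ r\text{ odd}}\frac{4\pi}{r}\log|Z_r(M)|=\Vol(M)
\end{equation}
for closed hyperbolic $M$. This has been proved by the saddle point method for certain families of Dehn fillings (see, \emph{e.g.},~\cite{Oh,WY,MWYY}). For a lower bound one must exclude cancellation in an oscillating sum, whose dimension grows with the manifold.

The aim of this article is a lower bound for generic surface bundles. We count mapping classes in large balls of the Teichm\"uller metric. Let $\sigma_r(\phi)$ be the spectral radius of $\rho_r(\phi)$, and let $\sigma_H(\phi)$ be the Mahler measure of the characteristic polynomial of $\phi$ on homology. For every $g\ge2$ and odd $r\ge5$, we prove that generic $\phi$ satisfy
\begin{equation}\label{intro}
\log\sigma_r(\phi)+\frac{r-3}{2r}\log\sigma_H(\phi)
\ \ge\ \left(\frac{(r-1)(r-3)}{4\pi r}-o(1)\right)\Vol(M_\phi).
\end{equation}
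It follows that $M_\phi$ has a cyclic cover $M$, of degree bounded in terms of $g$ and $r$, with
\[
\frac{4\pi}{r}\log|Z_r(M)|\ \ge\ \Bigl(1-\frac3r\Bigr)\Bigl(1-\frac4r\Bigr)\Vol(M)
\]
(Theorem~\ref{thm:main}). For $g=2$ and $r=5$, the inequality~\eqref{intro} is an asymptotic equality, and a single quantum invariant gives the volume:
\[
\Vol(M_\phi)=\Bigl(\frac{25\pi}{6}+o(1)\Bigr)\log|Z_5(M_\phi)|
\]
(Theorem~\ref{thm:two}). We stress that $r$ is fixed first, and that the exceptional mapping classes depend on $r$. We do not prove~\eqref{CY} for any fixed manifold.

The proof uses no state sum. At the root of unity of Chen and Yang, $\rho_r$ is the monodromy of the $(2,r)$ Virasoro minimal model. The vacuum vector of this model is a holomorphic function on Teichm\"uller space. Its poles at infinity are cancelled by a power of the determinant of the Laplacian, and this determinant is tied to the renormalized volume of quasi-Fuchsian manifolds. The sub-mean value property then gives~\eqref{intro}.

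The principle that a holomorphic subbundle bounds a Lyapunov exponent from below is due to Eskin--Kontsevich--M\"oller--Zorich~\cite{EKMZ}; see also~\cite{DD}. The use of determinants follows Eskin--Kontsevich--Zorich~\cite{EKZ}. Renormalized volume was applied to mapping tori in~\cite{KM,BB}, and Viaggi~\cite{Vi} proved a law of large numbers for volumes along random walks. Hamenst\"adt~\cite{Ha} compared Lyapunov exponents with homological eigenvalues of typical closed geodesics. Deroin and March\'e~\cite{DM} found complex hyperbolic geometry in the representations of level five, and Proposition~\ref{prop:negative} below is close to their work. Virasoro blocks of large positive central charge have been related to volume in the physics literature~\cite{CEZ}.

The plan is the following. Section~\ref{sec:teich} reduces the growth of spectral radii to Lyapunov exponents. Section~\ref{sec:vol} finds the volume of a generic mapping torus. Section~\ref{sec:g} proves the lower bound, for any strongly rational vertex operator algebra. Section~\ref{sec:two} treats genus two, by induction over the four surfaces used in~\cite{Hi}, and ends with double-torus knots. We first fix notation.

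\subsection{Preliminaries}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with mapping class group $\Mod$. For odd $r\ge5$, let $\rho_r$ be the projective representation of $\Mod$ on the $SO(3)$ space $V_r(\Sigma)$ of~\cite{BHMV}, with skein parameter $A=e^{\pi i/r}$. It preserves a nondegenerate Hermitian form. We normalize all projective representations by $|\det|=1$, so that they are defined up to a phase. We write $\sigma(\cdot)$ for spectral radius. Then
\[
|Z_r(M_\phi)|=|\tr\rho_r(\phi)|,\qquad
\sigma_r(\phi):=\sigma(\rho_r(\phi))=\limsup_{k\to\infty}|Z_r(M_{\phi^k})|^{1/k}.
\]

Let $\T$ be Teichm\"uller space with the metric $d=\frac12\log K$. Fix $o\in\T$ and put $|\phi|=d(o,\phi o)$. A property is \emph{generic} if the proportion of $\{\phi:|\phi|\le R\}$ having it tends to $1$ as $R\to\infty$. For real functions on $\Mod$ we write $a\gtrsim b$ if, for every $\epsilon>0$, the inequality $a(\phi)\ge b(\phi)-\epsilon|\phi|$ is generic. We write $a\simeq b$ if $a\gtrsim b$ and $b\gtrsim a$.

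For $X\in\T$, let $\tau(X)$ be the period matrix with respect to a fixed symplectic basis $a_j,b_j$. Put
\[
J(X)=-\tfrac12\log\det\im\tau(X),\qquad m(X)=1+\log^+\bigl(1/\mathrm{sys}(X)\bigr),
\]
where $\mathrm{sys}$ is the hyperbolic systole.

\section{Teichm\"uller Space}\label{sec:teich}

\subsection{Teichm\"uller Flow}
Let $\Q$ be the bundle over $\T$ of holomorphic quadratic differentials of area one. We identify $q\in\Q$ with a filling pair $(\alpha^+,\alpha^-)$ of measured foliations with intersection number one. The flow is $g_t(\alpha^+,\alpha^-)=(e^t\alpha^+,e^{-t}\alpha^-)$. We write $X_t=X_t(q)$ for the base point of $g_tq$, and $\xi^\pm(q)\in\PMF$ for the class of $\alpha^\pm$. The Thurston measure on measured foliations is $\Mod$-invariant and homogeneous of degree $h=6g-6$. Its square induces the Masur--Veech measure $\mu$ on $\Q$, which we scale so that $\Q/\Mod$ has mass one. We use three standard facts.

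\begin{itemize}
\item[(T1)] The measure $\mu$ is invariant under $g_t$ and under $q\mapsto e^{i\theta}q$. The flow on $\Q/\Mod$ is mixing, so $\Mod$ is ergodic on $\PMF\times\PMF$~\cite{Ma82,Ve}.
\item[(T2)] Almost every foliation is filling and uniquely ergodic, and the same holds for almost every $q$ over $o$~\cite{KMS}. For almost every $\xi$, any two rays with $\xi^+=\xi$ stay at bounded distance~\cite{Ma80}. For almost every $q$, the shortest curves of $X_t$ converge to $\xi^\pm(q)$ as $t\to\pm\infty$, in the boundary of the Gromov hyperbolic curve graph~\cite{MM,Kl}.
\item[(T3)] Let $\ell(q)$ be the length of the shortest saddle connection. Then $\log\ell$ is integrable on $\Q/\Mod$~\cite{MS}, and $m(X_0)=O(1+|\log\ell(q)|)$. Both $\log\ell(g_tq)$ and $m(X_t)$ are Lipschitz in $t$, and hence are $o(t)$ almost everywhere.
\end{itemize}

The points $X_t(e^{i\theta}q)$ form a circle of radius $t$ in the Teichm\"uller disc of $q$. This is a holomorphic disc in $\T$ with metric of curvature $-4$. Let $\mean_tu$ be the mean of a function $u$ on this circle. Suppose that $u(X_t)/t\to a$ almost everywhere, and that $u=O(1+t)$ on the circles of each disc. By Fubini's theorem and dominated convergence,
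\begin{equation}\label{mean}
\mean_tu/t\to a\qquad\text{for almost every }q .
\end{equation}
The same argument applies to upper bounds and upper limits.

Let $\Omega\subset\T$ be a finite union of Fenchel--Nielsen boxes, with lengths at most the Bers constant and twist angles in $[0,2\pi]$, whose translates cover $\T$. Its closure in augmented Teichm\"uller space is compact, and $d(o,X)=O(m(X))$ on $\Omega$. Choose measurably $n(X)\in\Mod$ with $n(X)^{-1}X\in\Omega$, and put $n_t=n(X_t)$.

\subsection{Generic Mapping Classes}
For a compact set $K\subset\Q$ we put
\[
\PP_t(K)=\{(\phi,q)\in\Mod\times K:\ q':=\phi^{-1}g_tq\in K\},
\]
with the product of counting measure and $\mu$. On this set $|\phi|=t+O(1)$, and $n_t^{-1}\phi$ takes finitely many values.

The distributions of $q$ and of $q'$ are bounded by a constant times $\mu$. Thus limits which hold almost everywhere, along the forward orbit of $q$ or the backward orbit of $q'$, hold in measure on $\PP_t(K)$. By mixing, the distribution of $(q,q')$ converges on products of Borel sets to a multiple of $\mu\times\mu$. Together with Lusin's theorem this gives the following.

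\begin{itemize}
\item[(M)] Let $u,u'$ be Borel maps from $K$ to Polish spaces, and let $U$ be an open set containing $(u(q),u'(q'))$ for $\mu\times\mu$-almost every pair. For each $\epsilon>0$ there is a compact subset of $U$ which, for all large $t$, contains $(u(q),u'(q'))$ outside a subset of $\PP_t(K)$ of measure $\epsilon$.
\end{itemize}

\begin{lemma}\label{lem:transfer}
Let $\mathcal{N}\subset\Mod$. Suppose that for every compact $K$ the measure of $\{(\phi,q)\in\PP_t(K):\phi\in\mathcal{N}\}$ tends to $0$ as $t\to\infty$. Then generic $\phi$ are not in $\mathcal{N}$.
\end{lemma}

\begin{proof}
Let $\|\alpha\|$ be the square root of extremal length at $o$. We have $i(\alpha,\beta)\le\|\alpha\|\|\beta\|$ and $\|\phi\alpha\|\le e^{T}\|\alpha\|$, where $T=|\phi|$. Let $\xi=\xi(\phi)$ be the foliation $\alpha^+$ of the geodesic from $o$ to $\phi o$, and let $\eta=\xi(\phi^{-1})$. Then $\|\xi\|=\|\eta\|=1$ and $\|\phi^{-1}\xi\|=\|\phi\eta\|=e^{-T}$. For $\|\alpha\|\le1$, the foliation $\alpha'=e^{-T}\phi\alpha$ therefore satisfies
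\begin{equation}\label{shadow}
i(\alpha,\eta)\le\|\alpha'\|\le1,\qquad i(\alpha',\xi)\le e^{-2T}.
\end{equation}
The same holds for $\beta'=e^{-T}\phi^{-1}\beta$, with $\xi$ and $\eta$ exchanged.

Fix filling uniquely ergodic foliations $\xi_0,\eta_0$ of norm one. Choose compact sets $\mathcal{A},\mathcal{B}$ of positive measure in the unit ball, with $i(\cdot,\eta_0)>0$ on $\mathcal{A}$ and $i(\cdot,\xi_0)>0$ on $\mathcal{B}$. Suppose that $(\xi,\eta)$ is near $(\xi_0,\eta_0)$ and that $T$ is large. By~\eqref{shadow}, for $\alpha\in\mathcal{A}$ the foliation $\alpha'$ is uniformly near a compact set of positive multiples of $\xi_0$. Hence the pairs $(\alpha',\beta)$ with $\beta\in\mathcal{B}$ stay in a compact set of filling pairs. So do the pairs
\[
(\alpha,\beta')=\phi^{-1}g_T(\alpha',\beta).
\]
The set of pairs $(\alpha',\beta)$ has measure $e^{-hT}$ times that of $\mathcal{A}\times\mathcal{B}$. After normalizing areas, we obtain a compact $K$ and $c_0>0$ such that
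\begin{equation}\label{mass}
\mu(K\cap g_{-t}\phi K)\ge c_0e^{-ht}\qquad(T\le t\le T+1).
\end{equation}

By~\cite{ABEM}, the number of $\phi$ with $|\phi|\le R$ is asymptotic to a positive multiple of $e^{hR}$, and their directions equidistribute to an absolutely continuous measure on the sphere over $o$. Choose a compact set of filling uniquely ergodic directions of measure greater than $1-\epsilon$, and cover its square by finitely many of the above neighborhoods. Then~\eqref{mass} holds with a single $K$ and $c_0$, except for a proportion $2\epsilon+o(1)$ of all $\phi$. By the hypothesis, only $o(e^{ht})$ elements of $\mathcal{N}$ with $t-1<|\phi|\le t$ satisfy~\eqref{mass}. We sum over $t$ and let $\epsilon\to0$.
\end{proof}

\subsection{Spectral Radius}
Let $\rho$ be a projective representation of $\Mod$ on a finite-dimensional space $V$ with a Hermitian norm $|\cdot|$. We call it \emph{tame} if $\log\|\rho(\phi)\|=O(1+|\phi|)$.

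For tame $\rho$, put $|w|_X=\max\{|\rho(\psi)^{-1}w|:\psi^{-1}X\in\Omega\}$. These norms are equivariant, and they differ from $|\rho(n(X))^{-1}w|$ by a factor $e^{O(m(X))}$. By (T3) we can apply the Oseledets theorem, on a finite manifold cover of $\Q/\Mod$. It splits $V$, for almost every $q$, according to the exponents $\lim_{t\to\pm\infty}t^{-1}\log|w|_{X_t}$. The map $q\mapsto-q$ reverses time, so the extreme exponents are $\pm\lambda(\rho)$ for some $\lambda(\rho)\ge0$. In particular,
\begin{equation}\label{lyap}
t^{-1}\log\|\rho(n_t)^{\pm1}\|\to\lambda(\rho)\qquad\text{almost everywhere.}
\end{equation}
By (T2) and (T3), the sum of the Oseledets spaces with exponent below a given number depends only on $\xi^+(q)$. The sum of those with exponent above a given number depends only on $\xi^-(q)$.

\begin{prop}\label{prop:radius}
For tame $\rho$ we have $\log\sigma(\rho(\phi))\simeq\lambda(\rho)|\phi|$.
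\end{prop}

\begin{proof}
We use Lemma~\ref{lem:transfer}. The upper bound follows from~\eqref{lyap}. Since $\sigma\ge1$, we may assume $\lambda=\lambda(\rho)>0$. Let $E(q)$ be the Oseledets space of exponent $-\lambda$, and let $E'(q)$ be the sum of the others.

On $\PP_t(K)$ the operator $\rho(\phi)$ maps $E(q')$ onto $E(q)$, and $E'(q')$ onto $E'(q)$. Outside a set of small measure, it multiplies lengths by at least $e^{(\lambda-\epsilon)t}$ on $E(q')$, and by at most $e^{\lambda't}$ on $E'(q')$. Here $\lambda'<\lambda$ is fixed, and we take $\epsilon<\lambda-\lambda'$.

For almost every pair $(q,q')$, the points $\xi^+(q)$ and $\xi^-(q')$ are the ends of an Oseledets regular orbit. Hence $E(q)$ is complementary to $E'(q')$. Let $P$ be the projection onto $E(q')$ along $E'(q')$. By (M), after discarding another set of small measure, there is a constant $C$ with $\|P\|\le C$ and $|w|\le C|Pw|$ on $E(q)$.

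Consider the cone $\{w:|w|\le2C|Pw|\}$. For $w$ in this cone, $\rho(\phi)w$ differs from $\rho(\phi)Pw\in E(q)$ by an exponentially small relative error. So for large $t$ the cone is preserved, and its vectors are expanded by at least $e^{(\lambda-2\epsilon)t}$. Iteration gives $\sigma(\rho(\phi))\ge e^{(\lambda-2\epsilon)t}$.
\end{proof}

\begin{lemma}\label{lem:null}
Let $\rho$ be irreducible, and let $\xi\mapsto S(\xi)$ be a measurable equivariant map from $\PMF$ to nonzero proper subspaces of $V$. For every proper subspace $W$ and every $w\ne0$, we have $S(\xi)\not\subset W$ and $w\notin S(\xi)$ almost everywhere.
\end{lemma}

\begin{proof}
Suppose that $S(\xi)\subset W$ on a set of positive measure, and take such a $W$ of least dimension. By minimality and ergodicity, almost every $S(\xi)$ lies in exactly one translate $W(\xi)$ of $W$. The set of pairs with $W(\xi)=W(\xi')$ is invariant and has positive measure, so it has full measure by (T1). Then $W$ is invariant, a contradiction. The second claim is the first one for the annihilators in $V^*$.
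\end{proof}

We apply this to the representation $\rho_H$ on the primitive part of $\bigwedge^gH_1(\Sigma;\mathbb{C})$. It is irreducible, and its spectral radius is $\sigma_H(\phi)$. The Hodge norms on $H_1$ at $X$ and $Y$ differ by at most a factor $e^{d(X,Y)}$. So $\rho_H$ is tame, and
\[
\Lambda:=\lambda(\rho_H)\le g .
\]
This number is the sum of the top $g$ Lyapunov exponents of $H_1(\Sigma)$. Up to an additive constant, $J(X)$ is the logarithm of the Hodge norm of $a_1\wedge\dots\wedge a_g$. It is therefore Lipschitz. By Lemma~\ref{lem:null} this vector has the top exponent almost everywhere, and we get
\begin{equation}\label{hodge}
J(X_t)/t\to\Lambda\quad\text{almost everywhere},\qquad\log\sigma_H(\phi)\simeq\Lambda|\phi| .
\end{equation}

\section{Hyperbolic Volume}\label{sec:vol}

\subsection{Renormalized Volume}
Let $\mathcal{R}(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline{Y}$. It is invariant under the diagonal action of $\Mod$. We need the following known properties.

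\begin{itemize}
\item[(V1)] The differential $d_X\mathcal{R}(X,Y)$ is given by the Schwarzian derivative of the Bers embedding~\cite{TT,KS}. By the Nehari bound, $\mathcal{R}(\cdot,Y)$ is Lipschitz, uniformly in $Y$~\cite{Sc}.
\item[(V2)] For pseudo-Anosov $\phi$, we have $\mathcal{R}(o,\phi^{-k}o)/k\to\Vol(M_\phi)$ as $k\to\infty$~\cite{KM,BB}.
\item[(V3)] If the shortest curves of $Y_k$ converge to a boundary point $\xi$ of the curve graph, then $d_X\mathcal{R}(X,Y_k)$ has a limit which depends only on $X$ and $\xi$.
\end{itemize}

To see (V3), recall that the Bers slice has compact closure. Each limit point has ending lamination $\xi$ by~\cite{BBCM}, and is then unique by the ending lamination theorem~\cite{BCM}.

That generic mapping classes are pseudo-Anosov is a theorem of Maher~\cite{Mah}. It also comes out of the next proof.

\begin{prop}\label{prop:vol}
There is a number $v$ such that $\mathcal{R}(X_t,o)/t\to v$ almost everywhere and $\Vol(M_\phi)\simeq v|\phi|$.
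\end{prop}

\begin{proof}
We write $(\cdot|\cdot)_X$ for the Gromov product in the curve graph, where a point of $\T$ stands for its set of shortest curves. Let $f(q,Y)$ be the derivative of $\mathcal{R}(X_t,Y)$ at $t=0$. Let $f(q)$ be its limit as $Y\to\xi^-(q)$, and put
\[
v=\int_{\Q/\Mod}f\,d\mu,\qquad
\omega_N(q)=\sup\bigl\{|f(q,Y)-f(q)|:(Y|\xi^-(q))_{X_0}\ge N\bigr\}.
\]
The functions $f$ and $\omega_N$ are $\Mod$-invariant and uniformly bounded. By (V3), $\int\omega_N\,d\mu\to0$ as $N\to\infty$.

Fix $B$. Since $X_s\to\xi^+(q)$ in the curve graph, $(Y|\xi^-(q))_{X_s}$ tends to infinity with $s$, uniformly over all $Y$ with $(Y|\xi^+(q))_o\le B$. Birkhoff's theorem for $f$ and $\omega_N$ now shows that, for almost every $q$,
\begin{equation}\label{uniform}
\mathcal{R}(X_t,Y)-\mathcal{R}(X_0,Y)=vt+o(t)
\quad\text{uniformly over }(Y|\xi^+(q))_o\le B .
\end{equation}
The choice $Y=o$ gives the first claim.

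On $\PP_t(K)$, the points $\phi o$ and $\phi^{-1}o$ are at bounded distance from $X_t(q)$ and $X_{-t}(q')$ respectively. By (M), the product $(\xi^+(q)|\xi^-(q'))_o$ is bounded outside a set of small measure. Hence, outside such a set, $(\phi o|\phi^{-1}o)_o$ is bounded, while the distance from $o$ to $\phi o$ in the curve graph tends to infinity.

By the local-to-global property of hyperbolic spaces, $\phi$ is then loxodromic, hence pseudo-Anosov, and $(\phi o|\phi^{-k}o)_o$ is bounded uniformly in $k\ge0$ and $t$. Since $(\phi o|\xi^+(q))_o$ is large, we can apply~\eqref{uniform} to every $Y=\phi^{-k}o$ with the same $B$. By (V1) and invariance,
\[
\mathcal{R}(o,\phi^{-k-1}o)-\mathcal{R}(o,\phi^{-k}o)
=\mathcal{R}(\phi o,\phi^{-k}o)-\mathcal{R}(o,\phi^{-k}o)=vt+o(t),
\]
uniformly in $k$. We average over $k$, and use (V2) and Lemma~\ref{lem:transfer}.
\end{proof}

\subsection{Determinant of the Laplacian}
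Let $D(X)$ be the zeta-regularized determinant of the hyperbolic Laplacian on functions. It is $\Mod$-invariant. We use the following results.

\begin{itemize}
\item[(D1)] The function $\log D+2J-\frac1{3\pi}\mathcal{R}(\cdot,o)$ is pluriharmonic on $\T$. Indeed, for a harmonic Beltrami differential $\nu$, the Levi form of $\log D+2J$ is $\frac1{12\pi}\int|\nu|^2$~\cite{ZT}, and that of $\mathcal{R}(\cdot,o)$ is $\frac14\int|\nu|^2$~\cite{TT,KS}. The integrals are taken against hyperbolic area.
\item[(D2)] We have $\log D=-\frac{\pi^2}{3}\sum_el_e^{-1}+O(m)$, where $l_e$ are the lengths of the short closed geodesics. This is Wolpert's estimate~\cite{Wo}, in which the small eigenvalues contribute $O(m)$ by~\cite{SWY}.
\item[(D3)] Let $q$ have simple zeros, and let $D_{\mathrm{fl}}(q)$ be the relative determinant of the flat Laplacian, as in~\cite{EKZ}. On a Teichm\"uller disc, $\log D_{\mathrm{fl}}+2J$ has constant Laplacian
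\[
\frac16\sum_j\frac{d_j(d_j+4)}{d_j+2}=\frac{10}{9}(g-1),
\]
where $d_j=1$ are the orders of the $4g-4$ zeros. Moreover, $-\log D_{\mathrm{fl}}$ is $\pi/3$ times the sum of the moduli of the flat cylinders of large modulus, up to $O(1+|\log\ell(q)|)$~\cite[Theorems 6 and 7]{EKZ}.
\end{itemize}

We compare the two determinants. Put $L=1+|\log\ell(q)|$. The collar of a short geodesic of length $l$ is an annulus $e^{-2\pi N}<|z|<1$ with $N=\pi/l+O(1)$. Write $q=p(z)\,dz^2/z^2$ there. Since $q$ has area one, the Laurent expansion gives
\[
p(z)=p_0+O\bigl(|z|+e^{-2\pi N}/|z|\bigr)
\]
away from the two ends. Every core circle has flat length at least $\ell(q)$. So either $N=O(L)$, or $|p_0|$ is at least a constant times $\ell(q)^2$. In the latter case, the collar is a flat cylinder apart from two end annuli of modulus $O(L)$. Conversely, a flat cylinder in this homotopy class has modulus at most $\pi/l$. Thus (D2) and (D3) give $\log D-\log D_{\mathrm{fl}}=O(L)$.

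A function with constant Laplacian $a$ on a disc of curvature $-4$ has circle means $at/2+O(1)$. We take circle means in (D1), and use~\eqref{mean}, (T3) and Proposition~\ref{prop:vol}. The result is $v/(3\pi)=\frac59(g-1)$, which proves the following.

\begin{theorem}\label{thm:vol}
We have $v=\frac{5\pi}{3}(g-1)$. That is, $\Vol(M_\phi)\simeq\frac{5\pi}{3}(g-1)\,|\phi|$.
\end{theorem}

\section{Surface of Genus $g$}\label{sec:g}

\subsection{Conformal Blocks}
Let $\mathcal{V}$ be a strongly rational vertex operator algebra, that is, one which is simple, self-dual, of CFT type, rational and $C_2$-cofinite. Its central charge $c$ and the lowest weights $h_i$ of its simple modules are rational. Put
\[
\kappa=-\min_ih_i\ge0,\qquad\ceff=c+24\kappa .
\]
Let $\mathcal{L}$ be the Hodge line bundle on $\overline{\mathcal{M}}_g$.

\begin{prop}[\cite{DGT1,DGT2,Gui,DW}]\label{prop:blocks}
The coinvariants of $\mathcal{V}$ form a vector bundle $\mathbb{V}$ on $\overline{\mathcal{M}}_g$ with the following properties.
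\begin{enumerate}
\item The bundle $\mathbb{V}\otimes\mathcal{L}^{-c/2}$, formed with local choices of the fractional power, has a flat logarithmic connection.
\item These bundles and their analogues with marked points form the modular functor of a modular fusion category. Its simple objects are the simple $\mathcal{V}$-modules, with the usual fusion rules and with twists $e^{2\pi ih_i}$.
\item Near a nodal curve with plumbing parameters $t_e$, label each node $e$ by a simple module $i_e$. The conformal blocks of the labelled normalization extend, by convergent sewing series, to a holomorphic frame of $\mathbb{V}^*$. In a local trivialization of $\mathcal{L}$, a flat frame is obtained by multiplying such sections by $\prod_et_e^{h_{i_e}}$ and by holomorphic units.
\end{enumerate}
\end{prop}

Let $V$ be the space of flat sections over $\T$, and let $\rho$ be the monodromy representation of $\Mod$ on $V$. By (3), Dehn twists act with finite order up to phase. So the stabilizer of a pants decomposition has finite projective image. The pants graph has finitely many orbits of edges, and therefore $\log\|\rho(\phi)\|$ is bounded linearly by the displacement of $\phi$ in this graph. The pants graph is quasi-isometric to the Weil--Petersson metric~\cite{Br}, which is dominated by a multiple of the Teichm\"uller metric. Hence $\rho$ is tame.

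\subsection{Vacuum Vector}
The class of the vacuum vector is a holomorphic section of $\mathbb{V}$. Trivialize $\mathcal{L}$ over $\T$ by the wedge product of the normalized abelian differentials, whose Hodge norm is $e^{-J}$. The vacuum becomes a holomorphic map
\[
F:\T\to V,
\]
and $e^{-cJ/2}F$ is $\rho$-equivariant up to phase.

Let $C$ be a multicurve. We have $V=\bigoplus_{\mathbf{i}}V_{\mathbf{i}}$, summed over labellings $\mathbf{i}=(i_e)$ of its components. Near a point where $C$ is pinched, Proposition~\ref{prop:blocks}(3) gives
\begin{equation}\label{sew}
e^{-cJ/2}F=\chi\sum_{\mathbf{i}}\Bigl(\prod_et_e^{h_{i_e}}\Bigr)F_{\mathbf{i}} .
\end{equation}
Here $F_{\mathbf{i}}$ takes values in $V_{\mathbf{i}}$ and is holomorphic across $t=0$. Its value at $t=0$ is, up to a nonzero scalar, the correlation function on the normalization with lowest weight vectors inserted at the nodes. The scalar $|\chi|$ is the power $c/2$ of the Hodge norm of a local generator of $\mathcal{L}$. That norm is bounded below, and it grows at most polynomially in the numbers $\log|t_e|^{-1}$. Hence $\log|\chi|=O(m)$.

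For a pants decomposition, the term with all labels trivial is nonzero. So $F$ is not identically zero.

We now define
\[
s=D^{6\kappa}e^{-cJ/2}F .
\]
This map is equivariant up to phase. We have $\log|t_e|^{-1}=2\pi^2/l_e+O(1)$, so (D2) reads
\begin{equation}\label{Dt}
D^{6\kappa}=e^{O(m)}\prod_e|t_e|^{\kappa}.
\end{equation}
Since $h_i+\kappa\ge0$, this factor cancels the poles in~\eqref{sew}. The closure of $\Omega$ is compact, and we conclude that $|s|\le e^{O(m)}$ on $\Omega$. By equivariance,
\begin{equation}\label{sbound}
\log|s(X)|\le\log\|\rho(n(X))\|+O(m(X))\qquad(X\in\T).
\end{equation}

On the other hand, we have the identity
\begin{equation}\label{u}
u:=\log|s|+\frac{\ceff}{2}J-\frac{2\kappa}{\pi}\mathcal{R}(\cdot,o)
=\log|F|+6\kappa\Bigl(\log D+2J-\frac1{3\pi}\mathcal{R}(\cdot,o)\Bigr).
\end{equation}
By (D1), $u$ is plurisubharmonic. For almost every $q$ we have $F(X_0)\ne0$, and so $\mean_tu\ge u(X_0)>-\infty$ for all $t$. The right side of~\eqref{sbound} and the functions $J$ and $\mathcal{R}(\cdot,o)$ are $O(1+t)$ on the circle of radius $t$. We divide by $t$ and apply~\eqref{mean}, with the limits given by~\eqref{lyap}, \eqref{hodge}, (T3) and Proposition~\ref{prop:vol}. This yields
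\begin{equation}\label{key}
\lambda(\rho)+\frac{\ceff}{2}\Lambda\ \ge\ \frac{2\kappa}{\pi}\,v .
\end{equation}
Propositions~\ref{prop:radius} and~\ref{prop:vol} turn~\eqref{key} into the following statement.

\begin{theorem}\label{thm:voa}
For every strongly rational vertex operator algebra and every $g\ge2$,
\[
\log\sigma(\rho(\phi))+\frac{\ceff}{2}\log\sigma_H(\phi)\ \gtrsim\ \frac{2\kappa}{\pi}\Vol(M_\phi).
\]
\end{theorem}

\subsection{Minimal Model}
Let $\mathcal{V}$ be the simple Virasoro algebra of type $(2,r)$, which is strongly rational~\cite{Wa,DLM}. Its simple modules are labelled by $i=0,2,\dots,r-3$, and their fusion rules are those of the $SO(3)$ theory. We have
\[
c=-\frac{(r-3)(3r-4)}{r},\qquad h_i=\frac{i(i+2)}{2r}-\frac i2,
\]
and hence
\begin{equation}\label{values}
\kappa=\frac{(r-1)(r-3)}{8r},\qquad\ceff=\frac{r-3}{r}.
\end{equation}

The modular categories with these fusion rules are the Galois conjugates of the $SO(3)$ category. They are parametrized by the primitive $r$-th root of unity $A^4$~\cite{FK,EM}. As $r$ is odd, the twist $A^8$ of the color $2$ determines $A^4$. Here $e^{2\pi ih_2}=e^{8\pi i/r}$, so we get the category with $A=e^{\pi i/r}$. A modular functor is determined by its genus zero data~\cite{AU}. Thus $\rho$ is $\rho_r$, up to duality and complex conjugation, which depend on orientation conventions. Neither changes the spectral radius, because $\rho_r$ preserves a Hermitian form.

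\begin{theorem}\label{thm:main}
Let $g\ge2$, and let $r\ge5$ be odd. Then
\[
\log\sigma_r(\phi)+\frac{r-3}{2r}\log\sigma_H(\phi)\ \gtrsim\ \frac{(r-1)(r-3)}{4\pi r}\Vol(M_\phi).
\]
For generic $\phi$ we have
\[
\frac{4\pi}{r}\log\sigma_r(\phi)\ \ge\ \Bigl(1-\frac3r\Bigr)\Bigl(1-\frac4r\Bigr)\Vol(M_\phi),
\]
and there is $k$ with $1\le k\le\dim V_r(\Sigma)$ such that
\[
\frac{4\pi}{r}\log|Z_r(M_{\phi^k})|\ \ge\ \Bigl(1-\frac3r\Bigr)\Bigl(1-\frac4r\Bigr)\Vol(M_{\phi^k}).
\]
\end{theorem}

\begin{proof}
The first claim is Theorem~\ref{thm:voa} with~\eqref{values}. By Theorem~\ref{thm:vol} and $\Lambda\le g$, we have $2\pi\Lambda/v\le12/5$. Hence
\[
\log\sigma_r(\phi)\gtrsim\frac{(r-3)(r-17/5)}{4\pi r}\Vol(M_\phi).
\]
Since $17/5<4$, the second claim holds with a margin proportional to $|\phi|$. For a matrix $U$ of size $N$, Newton's identities give $\sigma(U)\le C_N\max_{k\le N}|\tr U^k|^{1/k}$. The margin absorbs $C_N$, and $\Vol(M_{\phi^k})=k\Vol(M_\phi)$.
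\end{proof}

\section{Genus-Two Surface}\label{sec:two}

In this section $g=2$ and $r=5$. There are two colors, $0$ and $2$, and we have $h_2=-1/5$ and $c=-22/5$. We shall show that~\eqref{key} is an equality.

\subsection{Hermitian Form}
Let $\langle\,,\rangle$ be the invariant form on $V$, linear in the first argument. A pants decomposition gives an orthogonal basis, indexed by admissible colorings of the dual graph. Up to a common factor, the square norm of a basis vector is the product of the theta values at the vertices, divided by the product of the loop values at the edges~\cite{BHMV}. The loop value of the color $2$ is $1+2\cos(4\pi/5)<0$.

For either dual graph there are five colorings. The four which use the color $0$ have square norm $1$. The coloring $(2,2,2)$ has negative square norm. So the form has signature $(4,1)$. We call $w$ \emph{negative} if $\langle w,w\rangle<0$.

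For a multicurve $C$, let $F_C$ be the value at $t=0$ of the term of~\eqref{sew} with all labels equal to $2$. Locally, and up to a nonzero scalar, it is a holomorphic map from the stratum where $C$ is pinched to $V$. We put $F_\emptyset=F$. Since $h_2<h_0$, this term dominates wherever it is nonzero. Therefore, if $F_C$ is negative at a point, then $F_{C'}$ is negative near that point for every $C'\subset C$.

\subsection{Once-Punctured Torus and $4$-Punctured Sphere}
Suppose first that every component of $\Sigma\setminus C$ is a pair of pants or a once-punctured torus. Then $F_C$ lies on the line of a basis vector colored $(2,2,2)$. The three-point function of the primary field is nonzero, since it determines those of all descendants. The one-point function on the torus is a modular form of weight $-1/5$ with a unitary multiplier. Its leading exponent at the cusp is $h_2-c/24=-1/60$. It is therefore a nonzero multiple of the power $-2/5$ of the Dedekind eta function, and has no zeros. So $F_C$ is negative everywhere.

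Suppose next that $\Sigma\setminus C$ is a $4$-punctured sphere. Then $F_C$ lies in a plane of signature $(1,1)$. The primary field has a null vector at level two. Hence the two components of $F_C$ form a basis of solutions of a hypergeometric equation~\cite{BPZ}, whose three exponent differences are $h_0-h_2=1/5$.

Thus $F_C$ never vanishes, and its projectivization is the Schwarz map of the triangle with angles $\pi/5$. Its image, together with the vertices, is a round disc. The $(5,5,5)$ triangle group preserves only one circle, so the boundary of this disc is the circle of null lines. The disc contains a vertex given by the coloring $(2,2,2)$. So $F_C$ is again negative everywhere.

\subsection{Twice-Punctured Torus and Closed Surface}
Two strata remain, with moduli spaces $\mathcal{M}_{1,2}$ and $\mathcal{M}_2$. Both coarse spaces are affine of dimension at least two. We treat them in this order by the same argument.

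Let $\mathcal{K}$ be the set of points of the moduli space at which $F_C$ is not negative. By the previous cases $\mathcal{K}$ avoids a neighborhood of the boundary, so it is compact. Suppose that it is not empty. Embed the coarse space in some $\mathbb{C}^N$, and let $X$ maximize $\sum|z_j|^2$ on $\mathcal{K}$.

Since $F_C(X)$ is not negative, there is $w\ne0$ with $\langle w,w\rangle\le0$ and $\langle F_C(X),w\rangle=0$. The holomorphic function $\langle F_C,w\rangle$ vanishes on a germ of complex curve through $X$. This curve lies over $\mathcal{K}$, because the orthogonal complement of a negative vector is positive definite. By the maximum principle all $z_j$ are constant on the curve, which is absurd. We have proved the following.

\begin{prop}\label{prop:negative}
For every multicurve $C$, including $C=\emptyset$, the vector $F_C$ is negative at every point.
\end{prop}

\subsection{Exact Growth}
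Proposition~\ref{prop:negative} has two consequences on $\Omega$, whose closure is compact. The lines spanned by $F(X)$ stay in a compact set of negative lines. Also $|s|=e^{O(m)}$, by~\eqref{sew} and~\eqref{Dt}.

For $U\in U(4,1)$ and $y$ in a compact set of negative vectors, $|Uy|$ is comparable to $\|U\|$. Hence~\eqref{sbound} becomes
\[
\log|s(X)|=\log\|\rho(n(X))\|+O(m(X)).
\]
Fix a negative vector $w$. On the cone of negative vectors, $|y|$ is comparable to $|\langle y,w\rangle|$. So $\log|F|$ differs by a bounded amount from the pluriharmonic function $\log|\langle F,w\rangle|$. By~\eqref{u}, the means $\mean_tu$ are bounded in $t$, and~\eqref{key} is an equality.

In genus two the stratum with four simple zeros is hyperelliptic, and the formula of~\cite{EKZ} for hyperelliptic components gives $\Lambda=4/3$. Therefore
\[
\lambda(\rho_5)=\frac{2}{5\pi}\cdot\frac{5\pi}{3}-\frac15\cdot\frac43=\frac25 .
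\]
An element $U$ of $U(4,1)$ has at most one eigenvalue outside the unit circle, so $|\tr U|$ differs from $\sigma(U)$ by at most $4$. With Proposition~\ref{prop:radius} and Theorem~\ref{thm:vol} we arrive at the following.

\begin{theorem}\label{thm:two}
In genus two,
\[
\log|Z_5(M_\phi)|\ \simeq\ \frac25|\phi|\ \simeq\ \frac{6}{25\pi}\Vol(M_\phi).
\]
\end{theorem}

\subsection{Double-Torus Knots}
We regard $\Sigma$ as a Heegaard surface of $S^3$, and fix an essential simple closed curve $\gamma$ on it. Each $\phi(\gamma)$ is a double-torus knot. Let $V_\phi$ be its Jones polynomial, and let $\ell_\phi$ be its geodesic length on the hyperbolic surface $o$. The value at $e^{4\pi i/5}$ of the Jones polynomial is bounded over all torus knots. In genus two it obeys a power law.

\begin{coro}
We have $\log|V_\phi(e^{4\pi i/5})|\simeq\frac45\log\ell_\phi$.
\end{coro}

\begin{proof}
In the notation of Lemma~\ref{lem:transfer}, the length $\ell_\phi$ is comparable to $\|\phi\gamma\|$, and
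\[
e^{|\phi|}\,i(\gamma,\eta)\le\|\phi\gamma\|\le e^{|\phi|}\|\gamma\|.
\]
The direction $\eta$ equidistributes to a measure carried by filling foliations. So $\log\ell_\phi\simeq|\phi|$.

Let $w_1,w_2\ne0$ be the vectors of the two handlebodies, and let $Z(\gamma)$ be the operator by which the skein $\gamma$ acts on $V$. Up to a fixed nonzero factor, $|V_\phi(e^{4\pi i/5})|$ equals
\[
\bigl|\langle Z(\gamma)\rho_5(\phi)^{-1}w_1,\ \rho_5(\phi)^{-1}w_2\rangle\bigr| .
\]
The Lyapunov spectrum is $\frac25,0,0,0,-\frac25$. The top Oseledets line is null, and it depends only on $\xi^-$. The representation $\rho_5$ is irreducible~\cite{LW}. By Lemma~\ref{lem:null}, both $w_j$ have exponent $\frac25$ almost everywhere. So, in measure on $\PP_t(K)$, the vectors $\rho_5(\phi)^{-1}w_j$ have norm $e^{2t/5+o(t)}$, and their directions approach the top line $\mathbb{C}y$ at $q'$.

Let $\Pi$ be the orthogonal projection onto the subspace where $\gamma$ has color $0$. This subspace is positive definite. The operator $Z(\gamma)$ has two distinct eigenvalues $z_0,z_2$, one for each color. Since $\langle y,y\rangle=0$, we get
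\[
\langle Z(\gamma)y,y\rangle=(z_0-z_2)\langle\Pi y,\Pi y\rangle .
\]
This is nonzero for almost every $q'$, by Lemma~\ref{lem:null} with $W=\ker\Pi$. Hence $\log|V_\phi(e^{4\pi i/5})|=\frac45t+o(t)$ in measure, and Lemma~\ref{lem:transfer} finishes the proof.
\end{proof}

\section{Concluding Remarks}

The coefficient $r/4\pi$ of the volume conjecture has appeared here as the leading term of $2\kappa/\pi$, where $-\kappa$ is the lowest conformal weight of the $(2,r)$ minimal model. For a unitary theory $\kappa=0$, in agreement with the absence of exponential growth at the unitary root of unity.

The difference between the two sides of~\eqref{key} is governed by the zeros of the conformal blocks on Teichm\"uller space. In genus two and at level five we removed it by showing that a suitable block has no zeros. We do not know whether~\eqref{key} is an equality for all $g$ and $r$. To pass from generic mapping classes to a fixed one, as~\eqref{CY} requires, one would need to control these zeros along a given axis, uniformly in the level.

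\begin{thebibliography}{99}\small
\bibitem{AU} J.~E. Andersen and K. Ueno, \emph{Modular functors are determined by their genus zero data}, Quantum Topol. 3 (2012).
\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin, and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).
\bibitem{BPZ} A.~A. Belavin, A.~M. Polyakov, and A.~B. Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nuclear Phys. B 241 (1984).
\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum, and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).
\bibitem{Br} J. Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).
\bibitem{BB} J. Brock and K. Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res. Lett. 23 (2016).
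\bibitem{BBCM} J. Brock, K. Bromberg, R. Canary, and Y. Minsky, \emph{Convergence properties of end invariants}, Geom. Topol. 17 (2013).
\bibitem{BCM} J. Brock, R. Canary, and Y. Minsky, \emph{The classification of Kleinian surface groups, II}, Ann. of Math. 176 (2012).
\bibitem{CY} Q. Chen and T. Yang, \emph{Volume conjectures for the Reshetikhin--Turaev and the Turaev--Viro invariants}, Quantum Topol. 9 (2018).
\bibitem{Ch} I. Cherednik, \emph{Jones polynomials of torus knots via DAHA}, Int. Math. Res. Not. (2013).
\bibitem{CEZ} S. Collier, L. Eberhardt, and M. Zhang, \emph{Solving 3d gravity with Virasoro TQFT}, SciPost Phys. 15 (2023).
\bibitem{CS} J. Cooke and P. Samuelson, \emph{On the genus two skein algebra}, J. London Math. Soc. 104 (2021).
\bibitem{DGT1} C. Damiolini, A. Gibney, and N. Tarasca, \emph{Conformal blocks from vertex algebras and their connections on $\overline{\mathcal{M}}_{g,n}$}, Geom. Topol. 25 (2021).
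\bibitem{DGT2} C. Damiolini, A. Gibney, and N. Tarasca, \emph{On factorization and vector bundles of conformal blocks from vertex algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem{DW} C. Damiolini and L. Woike, \emph{Modular functors from conformal blocks of rational vertex operator algebras}, preprint (2025).
\bibitem{DD} J. Daniel and B. Deroin, \emph{Lyapunov exponents of the Brownian motion on a K\"ahler manifold}, Math. Res. Lett. 26 (2019).
\bibitem{DM} B. Deroin and J. March\'e, \emph{Toledo invariants of topological quantum field theories}, preprint (2022).
\bibitem{DLM} C. Dong, H. Li, and G. Mason, \emph{Modular-invariance of trace functions in orbifold theory and generalized Moonshine}, Comm. Math. Phys. 214 (2000).
\bibitem{EM} C. Edie-Michell and S. Morrison, \emph{A field guide to categories with $A_n$ fusion rules}, preprint (2017).
\bibitem{EKMZ} A. Eskin, M. Kontsevich, M. M\"oller, and A. Zorich, \emph{Lower bounds for Lyapunov exponents of flat bundles on curves}, Geom. Topol. 22 (2018).
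\bibitem{EKZ} A. Eskin, M. Kontsevich, and A. Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).
\bibitem{FK} J. Fr\"ohlich and T. Kerler, \emph{Quantum Groups, Quantum Categories and Quantum Field Theory}, Lecture Notes in Math. 1542, Springer, 1993.
\bibitem{Gui} B. Gui, \emph{Convergence of sewing conformal blocks}, Commun. Contemp. Math. 26 (2024).
\bibitem{Ha} U. Hamenst\"adt, \emph{Typical properties of periodic Teichm\"uller geodesics: Lyapunov exponents}, Ergodic Theory Dynam. Systems 43 (2023).
\bibitem{Hi} K. Hikami, \emph{DAHA and skein algebra of surfaces: double-torus knots}, Lett. Math. Phys. 109 (2019), arXiv:1901.02743.
\bibitem{Ka} R.~M. Kashaev, \emph{The hyperbolic volume of knots from the quantum dilogarithm}, Lett. Math. Phys. 39 (1997).
\bibitem{KMS} S. Kerckhoff, H. Masur, and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).
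\bibitem{Kl} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).
\bibitem{KM} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018).
\bibitem{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).
\bibitem{LW} M. Larsen and Z. Wang, \emph{Density of the $SO(3)$ TQFT representation of mapping class groups}, Comm. Math. Phys. 260 (2005).
\bibitem{Mah} J. Maher, \emph{Asymptotics for pseudo-Anosov elements in Teichm\"uller lattices}, Geom. Funct. Anal. 20 (2010).
\bibitem{Ma80} H. Masur, \emph{Uniquely ergodic quadratic differentials}, Comment. Math. Helv. 55 (1980).
\bibitem{Ma82} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).
\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I}, Invent. Math. 138 (1999).
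\bibitem{MS} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).
\bibitem{MWYY} Y. Meng, B. Wu, T. Yang, and Y. Yang, \emph{On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.
\bibitem{MuMu} H. Murakami and J. Murakami, \emph{The colored Jones polynomials and the simplicial volume of a knot}, Acta Math. 186 (2001).
\bibitem{Oh} T. Ohtsuki, \emph{On the asymptotic expansion of the quantum $SU(2)$ invariant at $q=\exp(4\pi\sqrt{-1}/N)$ for closed hyperbolic 3-manifolds obtained by integral surgery along the figure-eight knot}, Algebr. Geom. Topol. 18 (2018).
\bibitem{Sc} J.-M. Schlenker, \emph{The renormalized volume and the volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. 20 (2013).
\bibitem{SWY} R. Schoen, S. Wolpert, and S.-T. Yau, \emph{Geometric bounds on the low eigenvalues of a compact surface}, Proc. Sympos. Pure Math. 36 (1980).
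\bibitem{TT} L.~A. Takhtajan and L.-P. Teo, \emph{Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. 239 (2003).
\bibitem{Ve} W.~A. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).
\bibitem{Vi} G. Viaggi, \emph{Volumes of random 3-manifolds}, J. Topol. 14 (2021).
\bibitem{Wa} W. Wang, \emph{Rationality of Virasoro vertex operator algebras}, Int. Math. Res. Not. (1993).
\bibitem{Wo} S. Wolpert, \emph{Asymptotics of the spectrum and the Selberg zeta function on the space of Riemann surfaces}, Comm. Math. Phys. 112 (1987).
\bibitem{WY} K.~H. Wong and T. Yang, \emph{On the volume conjecture for hyperbolic Dehn-filled 3-manifolds along the figure-eight knot}, preprint (2020).
\bibitem{ZT} P.~G. Zograf and L.~A. Takhtajan, \emph{A local index theorem for families of $\bar\partial$-operators on Riemann surfaces}, Russian Math. Surveys 42 (1987).
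\end{thebibliography}

\end{document}
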